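\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\sn}{\mathsf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\tu}{\tilde u}

\begin{document}

\title[The sharp defocusing condition]{Global solutions for 1D cubic
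dispersive equations: the sharp defocusing condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one dimensional Schr\"odinger flows whose cubic nonlinearity has a
bounded smooth symbol $c$. Ifrim and Tataru showed that small $L^2$ data
produce global dispersive solutions when $c$ is conservative and
$c(\xi,\xi,\xi)$ has a positive lower bound. We prove that the single condition
$c(\xi,\xi,\xi)\geq 0$ suffices, with no restriction on the zero set. The
solutions obey global $L^6$ Strichartz and bilinear $L^2$ bounds whose size is
that of the linear flow. Conversely, these bounds force
$c(\xi,\xi,\xi)\geq0$. The proof combines a pseudodifferential gauge
transformation with interaction Morawetz estimates on all frequency scales
between $c(\xi,\xi,\xi)$ and $1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

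In one space dimension a cubic nonlinearity eventually competes with
dispersion, however small the data. Ifrim and Tataru \cite{IT1,ITc} conjectured
that small data nevertheless yield global dispersive solutions, without any
spatial localization, as soon as the nonlinearity is defocusing. The purpose of
this article is to find exactly what ``defocusing'' has to mean in the class of
equations for which they first proved the conjecture.

\subsection{Cubic NLS problems on the line}
The equation is
\begin{equation}\label{nls}
iu_t+u_{xx}=C(u,\bar u,u),\qquad u(0)=\mathfrak u_0,
\end{equation}
where $C$ is trilinear and translation invariant. Its symbol
$c(\xi_1,\xi_2,\xi_3)$ is symmetric in $\xi_1,\xi_3$, and $c=1$ gives the cubic
NLS. We write
\[
\gamma(\xi)=c(\xi,\xi,\xi).
\]
The hypotheses of \cite{IT1} are:
\begin{enumerate}[label=(H\arabic*)]
\item $c$ and each of its derivatives are bounded on $\R^3$;
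\item $\Im c(\xi,\xi,\eta)=0$ for all $\xi,\eta$;
\item $\inf\gamma>0$.
\end{enumerate}
Under them, \cite[Theorem 1]{IT1} gives for
$\|\mathfrak u_0\|_{L^2}\le\epsilon\ll1$ a global solution with
\begin{equation}\label{old}
\|u\|_{L^\infty_tL^2_x}\lesssim\epsilon,\qquad
\|u\|_{L^6_{t,x}}\lesssim\epsilon^{\frac23},\qquad
\sup_h\|\partial_x(u\,\bar u(\cdot+h))\|_{L^2_tH^{-1/2}_x}\lesssim\epsilon^2.
\end{equation}

This has been extended to quasilinear flows \cite{IT3} and to other dispersion
relations \cite{IT4}, with a conservative condition which asks that $c$ and
$\nabla c$ be real on the diagonal. Whether the condition on $\nabla c$ is
needed was left open in \cite{ITc}. Ifrim, Martinez and Tataru \cite{IMT} have
recently removed it, and reached smallness in $H^s$ for $s>-\frac12$, for a
narrower class of symbols which are smooth on the dyadic scale. All of these
global results assume that $\gamma$ is strictly positive, because that is the
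source of their $L^6$ bound. If (H3) is dropped, the available general result
is the $\epsilon^{-8}$ lifespan of \cite{IT2}.

Another line of work treats particular derivative nonlinearities of the form
$u\,m(D)|u|^2$, for which $\gamma$ is constant. It includes the null gauge
forms of Ozawa and Tsutsumi \cite{OT}, and Hadama's small data $L^2$ theory
\cite{Had} for the intermediate and Calogero--Moser equations.

\subsection{The main result}
We replace both (H2) and (H3) by
\begin{enumerate}[label=(D)]
\item $\gamma(\xi)\in[0,\infty)$ for all $\xi\in\R$.
\end{enumerate}
Solutions and uniqueness are understood as in the local theory of \cite{IT1},
recalled in Section~\ref{s:local}.

\begin{theorem}\label{t:main}
Assume (H1) and (D). There is $\epsilon_0>0$ such that for
$\|\mathfrak u_0\|_{L^2}\le\epsilon\le\epsilon_0$ the problem \eqref{nls} has a
unique global solution, with the following properties:
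\begin{enumerate}[label=(\roman*)]
\item Uniform $L^2$ bound:
\[ \|u\|_{L^\infty_tL^2_x}\lesssim\epsilon. \]
\item Strichartz bound:
\[ \|u\|_{L^6_{t,x}}\lesssim\epsilon. \]
\item Bilinear bound:
\[
\|(\epsilon^2+|D|)^{-\frac12}\partial_x(u\,\bar u(\cdot+h))\|_{L^2_{t,x}}
\lesssim\epsilon^2,\qquad h\in\R.
\]
\end{enumerate}
Both $\epsilon_0$ and the implicit constants depend only on the bounds in (H1).
\end{theorem}

The hypothesis cannot be weakened:

\begin{theorem}\label{t:converse}
Assume (H1). Suppose that all sufficiently small $L^2$ data yield solutions on
$\R\times\R$ with
$\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^6_{t,x}}\lesssim\|\mathfrak u_0\|_{L^2}$.
Then (D) holds.
\end{theorem}

Thus (D) characterizes the symbols in the class (H1) for which small solutions
satisfy the linear $L^2$ and $L^6$ estimates. The function $\gamma$ may vanish
on any closed set, and to infinite order. For instance, Theorem~\ref{t:main}
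applies to the frequency truncated nonlinearity $A(|Au|^2Au)$, where $A=a(D)$
with real $a\in C_0^\infty$ and $\gamma=a^4$. For $(V*|u|^2)u$ with a complex
Schwartz kernel, the criterion is $\int V\in[0,\infty)$.

The bounds (i)--(iii) imply \eqref{old}. When (H2) and (H3) hold, the gain in
the dependence on $\epsilon$ can already be obtained by rescaling \eqref{old}.
The substance of Theorem~\ref{t:main} is that nothing is lost as $\gamma$
degenerates. Three ideas enter the proof.

\medskip
\emph{1. Density-flux and interaction Morawetz identities.}
We use the framework of \cite{IT1}: corrected localized densities, maximal
frequency envelopes, and a nonlocal form of the interaction estimates of
\cite{CKSTT,PV}. As in \cite{IT3,IMT}, we allow quartic remainders which are
controlled by bilinear norms. This gives all the unit scale bounds except the
one in $L^6$.

\medskip
\emph{2. A gauge transformation.}
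A normal form \cite{Sh} and a pseudodifferential gauge reduce \eqref{nls} to an
equation whose whole cubic term has the factor $\gamma(D)$ in front. Gauge
transformations are classical for derivative NLS \cite{HO,OT}. Like the one of
Doi \cite{Doi}, ours depends on the frequency and need not be unitary.

\medskip
\emph{3. Morawetz estimates on many scales.}
At frequency scale $N$ the reduced nonlinearity has strength $N+\gamma/N$,
which is summable over dyadic $\gamma\lesssim N\le1$. We use the sign of
$\gamma$ only on intervals of length about $\gamma$, and transversality on all
larger scales. Letting a nonnegative symbol choose its own scale is an idea of
Fefferman and Phong \cite{FP}. Passing from bilinear to linear bounds by a
Whitney decomposition goes back to \cite{TVV}.

\subsection{An outline of the paper}
Sections~\ref{s:not} and \ref{s:local} contain notations and the local theory.
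Sections~\ref{s:df} and \ref{s:mor} establish density-flux and Morawetz
estimates at an arbitrary scale, with variable coefficients.
Section~\ref{s:boot} sets up the bootstrap and closes its energy and bilinear
parts. Its $L^6$ part takes up Sections~\ref{s:gauge} and \ref{s:L6}.
Theorems~\ref{t:main} and \ref{t:converse} are proved in
Sections~\ref{s:global} and \ref{s:nec}.

\section{Notations and preliminaries}\label{s:not}

We write $\cL=i\partial_t+\partial_x^2$, $D=-i\partial_x$ and
$v^h=v(\cdot+h)$, and $\cM$ is the maximal function in $x$. The space-time
$L^p$ norm over the time interval at hand is $\|\cdot\|_p$. We fix an even
cutoff $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on
$[-\frac12,\frac12]$. Let
\[
\cB(v,w)=\sup_h\|\partial_x(v\bar w^h)\|_2^2 .
\]
If the Fourier supports of $v,w$ are at distance $d$, then
$\|vw^h\|_2^2\le d^{-2}\cB(v,w)$.

Implicit constants depend only on (H1) and on fixed numerical parameters. The
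small constant $\delta>0$ is chosen last.

\subsection{Lattice decompositions and frequency envelopes}
Let $p_k=p_0(\cdot-k)$ be a smooth partition of unity with $p_0$ supported in
$[-1,1]$. Set $u_k=P_ku=p_k(D)u$ and $u_A=\sum_{k\in A}u_k$.

A positive sequence $\alpha$ is \emph{admissible} if its discrete maximal
function is bounded by a universal multiple of $\alpha$. Every $\ell^2$
sequence lies under an admissible one of comparable norm
\cite[Lemma 2.2]{IT1}. Admissibility gives
$\alpha_l\lesssim\la k-l\ra\alpha_k$.

Let $\|\alpha\|_{\ell^2}=\delta$. Summing over $k_1-k_2+k_3=k+O(1)$, with
$d=1+\max|k_j-k|$, we have
\begin{equation}\label{sums}
\sum d^{-1}\alpha_{k_1}\alpha_{k_2}\alpha_{k_3}\lesssim\delta^2\alpha_k,
\qquad
\sum d^{-\frac12}\alpha_{k_1}\alpha_{k_2}\alpha_{k_3}\lesssim\delta^3 .
\end{equation}
Indeed, two of the indices satisfy $\la k_j-k\ra\approx d$. For $d$ in a dyadic
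range and the third index fixed, Cauchy--Schwarz bounds their sum by
$\sum_{\la j-k\ra\approx d}\alpha_j^2$. The third index contributes
$O(\min(d\alpha_k,d^{1/2}\delta))$.

\subsection{Multilinear forms}
The entries of a form are alternately unconjugated and conjugated, and the
symbol $1$ gives the product. We abbreviate $C(u,\bar u,u)$ to $C(u)$. If a
symbol depends on $(t,x)$, it is evaluated at the output point unless stated
otherwise. We put $\Delta\xi=\xi_1-\xi_2+\cdots$ and
$\Delta\xi^2=\xi_1^2-\xi_2^2+\cdots$. For trilinear forms
$\xi_4=\xi_1-\xi_2+\xi_3$.

A \emph{bump at scale $N$} is a symbol supported in a cube of side $O(N)$, with
derivatives of order $j$ of size $O(N^{-j})$. We tacitly cut symbols off
outside the Fourier supports of their entries. Wherever the cube is, the kernel
of a bump is $O(\prod\omega_N(h_j))$, with $\omega_N(h)=N\la Nh\ra^{-10}$. So
the form is bounded pointwise by $\prod[v_j]_N$, where
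\[
[v]_N=\omega_N*|v|\lesssim\min(\cM v,\ N^{\frac12}\|v\|_{L^2_x}).
\]
In particular, estimates for products which are uniform under separate
translations of the factors carry over to such forms. We also set
\[
\cD_N(z)=\iint|\partial_x(z^h\bar z^{h'})|\,\omega_N(h)\omega_N(h')\,dh\,dh',
\qquad \|\cD_N(z)\|_2^2\lesssim\cB(z,z).
\]

\begin{lemma}\label{l:pairs}
Among $2n\ge4$ numbers $\xi_j$ of diameter $d$ there are two disjoint pairs,
each with separation at least $(d-|\Delta\xi|)/n$.
\end{lemma}
\begin{proof}
Sort them as $x_1\le\dots\le x_{2n}$ and take $(x_1,x_{2n-1})$, $(x_2,x_{2n})$.
If one of these gaps is $s$, then all the numbers but one lie in an interval of
length $s$. Solving for the last one gives $d\le ns+|\Delta\xi|$.
\end{proof}

\subsection{Symmetries}
A Galilean transformation translates $c$ along the diagonal, and
$u\mapsto\bar u(-t)$ replaces $c(\xi)$ by $\bar c(-\xi)$. The scaling
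$u\mapsto\mu u(\mu^2t,\mu x)$ replaces it by $c(\xi/\mu)$. For $\mu\ge1$ all
three preserve (D) and the bounds in (H1).

\section{Local well-posedness}\label{s:local}

The following result uses only (H1).

\begin{proposition}[{\cite[Theorem 4 and Corollary 3.7]{IT1}}]\label{p:local}
Let $\|P_k\mathfrak u_0\|_{L^2}\le a_k$, with $a$ admissible and small in
$\ell^2$. Then \eqref{nls} has a solution on $[0,1]$, unique in a small ball of
a space $X\subset C([0,1];L^2)$, and
\[
\|u_k\|_{L^\infty L^2}+\|u_k\|_6\lesssim a_k,\qquad
\cB(u_k,u_l)\lesssim\la k-l\ra a_k^2a_l^2 .
\]
\end{proposition}

The solution is obtained by contraction in $X$, whose norm is an $\ell^2$ sum
over unit frequency intervals. The multipliers $\chi(D/R)$ are uniformly
bounded on $X$ and tend strongly to the identity. Hence $u$ is the limit in
$C_tL^2$, as $R\to\infty$, of the solutions with nonlinearity $C(\chi(D/R)u)$,
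for as long as these remain small.

The truncated symbols satisfy (H1) uniformly, and they satisfy (D) if $c$ does.
The truncated forms are bounded on $L^2$, so their solutions are unique in
$C_tL^2$. In particular the notion of solution is compatible with the
symmetries above. By Fatou's lemma it suffices to prove the bounds of
Theorem~\ref{t:main} for compactly supported $c$. We assume this through
Section~\ref{s:global}; it justifies the differentiations in time below.

\section{Density-flux identities}\label{s:df}

\subsection{The division lemma}
By symmetry, no condition on the gradient is needed.

\begin{lemma}\label{l:div}
Let $q$ be a bump at scale $N$ supported in $|\xi|\lesssim N$. Assume that it
vanishes on the diagonal and that
$q(\xi_1,\xi_2,\xi_3,\xi_4)=q(\xi_3,\xi_4,\xi_1,\xi_2)$. Then
\begin{equation}\label{div}
q=i\Delta\xi^2\,b-i\Delta\xi\,r+(\xi_1-\xi_2)(\xi_3-\xi_4)q_1
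+(\xi_1-\xi_4)(\xi_3-\xi_2)q_2,
\end{equation}
where $N^2b$, $Nr$, $N^2q_1$, $N^2q_2$ are bumps which depend linearly on $q$.
\end{lemma}
\begin{proof}
Let $N=1$. Use as coordinates the average $\xi_*$ of the frequencies and
\[
s=\Delta\xi,\qquad y_1=\xi_1-\xi_2-\xi_3+\xi_4,\qquad
y_2=\xi_1+\xi_2-\xi_3-\xi_4 .
\]
The restriction of $q$ to $s=0$ is even in $y$ and vanishes at $y=0$. By
Taylor's formula $q$ is a smooth combination of $s,y_1^2,y_2^2,y_1y_2$. Now use
\begin{gather*}
y_1^2=s^2-4(\xi_1-\xi_2)(\xi_3-\xi_4),\qquad
y_2^2=s^2-4(\xi_1-\xi_4)(\xi_3-\xi_2),\\
y_1y_2=2\Delta\xi^2-4\xi_*s,
\end{gather*}
and multiply by a fixed cutoff equal to $1$ on the support of $q$.
\end{proof}

\subsection{Localized density-flux identities}

\begin{definition}\label{d:loc}
A \emph{localized equation} with scale $N$, center $\xi_0$ and strength
$\lambda\lesssim1$ is a relation
\[
\cL v=\cN_\phi(z)+f,\qquad v=\phi(D)z,
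\]
with the following properties. The function $z$ has frequencies $\xi_0+O(N)$
and $\|z\|_{L^\infty L^2}\lesssim\delta$, and $\phi$ is a real bump at scale
$N$. The trilinear form $\cN_\phi$ has a symbol $\sn(t,x;\xi_1,\xi_2,\xi_3)$
which is real on the diagonal. With $D_t=\partial_t+2\xi_0\partial_x$, the
symbols $\sn$, $D_t\sn$, $\partial_x\sn$ are bumps at scale $N$ multiplied by
$\lambda N$, $\lambda N\tau_0(t,x)$, $\lambda N\tau_1(t,x)$ respectively.
\end{definition}

To such an equation we attach two functions of time,
$\sM=\|v\|_{L^2_x}^2+\lambda\|z\|_{L^2_x}^4$ and
\begin{equation}\label{E}
\cE=\int[f]_N[v]_N\,dx
+\frac\lambda N\int\Big(\cD_N(z)^2+[\cL z]_N[z]_N^3+\tau_0[z]_N^4\Big)dx
+\lambda\|\tau_1\|_{L^3_x}\|z\|_{L^6_x}^4 .
\end{equation}

\begin{proposition}\label{p:df}
Let $a(\xi_1,\xi_2)$ be a bump at scale $N$. Let $A$, $A_1$ be the quadratic
forms in $v$ with symbols $a$ and $(\xi_1+\xi_2-2\xi_0)a$. Then
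\[
D_t(A+B)+\partial_x(A_1+R)=F,\qquad \|F\|_{L^1_x}\lesssim\cE,
\]
where $B,R$ are quartic forms in $z$ whose symbols are bumps multiplied by
$\lambda/N$ and $\lambda$. All three of $B,R,F$ are linear in $a$.
\end{proposition}
\begin{proof}
Take $\xi_0=0$. Then
$\partial_tA+\partial_xA_1=-iA(\cL v,\bar v)+iA(v,\overline{\cL v})$. The
source $f$ accounts for the first term of $\cE$. In the remaining part we
evaluate $\sn$ at the output point of $A$. This displaces its argument by
$O(N^{-1})$ on average, at the cost of the last term of $\cE$. What is left is
the quartic form in $z$ with symbol
\begin{equation}\label{qa}
q_a=-ia(\xi_1-\xi_2+\xi_3,\xi_4)\,\sn(\xi_1,\xi_2,\xi_3)\phi(\xi_4)
+ia(\xi_1,\xi_2-\xi_3+\xi_4)\,\phi(\xi_1)\overline{\sn(\xi_2,\xi_3,\xi_4)} .
\end{equation}
This vanishes on the diagonal. Symmetrize it, and apply Lemma~\ref{l:div} for
each $(t,x)$ to define $b$ and $r$. The expression
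$\partial_tB+\partial_xR$ cancels the first two terms in \eqref{div}. It also
produces terms containing $\cL z$, $\partial_tb$ or $\partial_xr$. These, and
the last two terms in \eqref{div}, are bounded by \eqref{E}.
\end{proof}

\section{Interaction Morawetz estimates}\label{s:mor}

\begin{proposition}\label{p:mor}
(a) Consider two localized equations on $[0,T]$ with the same scale and
comparable strengths, and let $d=1+|\xi_0-\xi_0'|/N$. Then
\[
\begin{aligned}
\frac{\cB(v,v')}{dN}\lesssim{}&\sum_{t=0,T}\sM\sM'
+\int_0^T(\sM'\cE+\sM\cE')\,dt\\
&+d\lambda\sup_h\iint\big([z]_N^4[z'^h]_N^2+[z]_N^2[z'^h]_N^4\big)\,dx\,dt .
\end{aligned}
\]
(b) Consider one localized equation with $\lambda\approx1$ and $\phi=\psi^3$,
where $\psi$ is a real bump. Suppose that $\sn$ differs by $\delta^2N$ times a
bump from a symbol which is independent of $(t,x)$ and has diagonal values
$\phi\gamma$. Suppose also that near the support of $\psi$ the function
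$\gamma/N$ is comparable to $1$ and smooth at scale $N$. Then
\[
\|\psi^2(D)z\|_6^6\lesssim\sum_{t=0,T}\sM^2+\int_0^T\sM\cE\,dt
+\delta\big(\|z\|_6^6+N^{-1}\cB(z,z)\big).
\]
\end{proposition}
\begin{proof}
(a) Take $\xi_0=0$. Since $v'$ can be translated, it is enough to consider
$h=0$ on the left. The densities
\[
M=|v|^2,\qquad P=2\Im(\bar vv_x),\qquad E=4|v_x|^2-\partial_x^2|v|^2
\]
have symbols $1$, $\xi_1+\xi_2$ and $(\xi_1+\xi_2)^2$. With
$M^\sharp=M+B_m$ and $P^\sharp=P+B_p$, Proposition~\ref{p:df} gives
\[
\partial_tM^\sharp+\partial_x(P+R_m)=F_m,\qquad
\partial_tP^\sharp+\partial_x(E+R_p)=F_p .
\]
For $v'$ we apply it to $1$ and $(\xi_1+\xi_2-2\xi_0')/N$ and take linear
combinations. This yields the same identities, where $B'_m$, $B'_p$, $R'_m$,
$R'_p$ are bounded by $\lambda N^{-1}[z']_N^4$ times $1$, $dN$, $dN$, $(dN)^2$,
and $\|F'_p\|_{L^1_x}\lesssim dN\cE'$. The functional
\[
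\mathbf I=\Re\iint_{x>y}\big(P^\sharp(x)M'^\sharp(y)
-M^\sharp(x)P'^\sharp(y)\big)\,dx\,dy
\]
is $O(dN\sM\sM')$. Up to $O(dN(\sM'\cE+\sM\cE'))$, its derivative is
\[
\Re\int\big((E+R_p)M'^\sharp+M^\sharp(E'+R_p')-P^\sharp(P'+R_m')
-(P+R_m)P'^\sharp\big)\,dx .
\]
The quartic part equals
$\int(EM'+ME'-2PP')\,dx=4\|\partial_x(v\bar v')\|_{L^2_x}^2$. The parts of
degree six and eight have integrands
$O(\lambda d^2N([z]_N^4[z']_N^2+[z]_N^2[z']_N^4))$. Integration in time proves
(a).

(b) Now $v'=v$, and the part of degree six is
$2\int(MR_p+EB_m-PR_m-PB_p)\,dx$. At the diagonal point $\xi$ its symbol is
\[
2\phi^2\big[(r_p-2\xi b_p)-2\xi(r_m-2\xi b_m)\big].
\]
Let $\partial$ be the derivative in the direction $\frac14(1,-1,1,-1)$, which
is invariant under our symmetrization. By \eqref{div},
$r-2\xi b=i\partial q$ on the diagonal. So the bracket is $i\partial q_a$ for
$a(\eta_1,\eta_2)=\eta_1+\eta_2-2\xi$. The two factors $a$ in \eqref{qa} vanish
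at our point and have derivatives $\frac12$ and $-\frac12$. Thus
$i\partial q_a=\phi\,\sn$, and the diagonal symbol is $2\phi^3\sn$.

The construction is real linear in $\sn$. After division by $N$, the symbol is
therefore
\[
\prod_{j=1}^6\big(\psi^2(2\gamma/N)^{\frac16}\big)(\xi_j)
+\sum_{i\ \mathrm{odd},\ j\ \mathrm{even}}\frac{\xi_i-\xi_j}N\,q_{ij}
+\delta^2q_0
\]
with bumps $q_{ij},q_0$. The first term controls $\|\psi^2(D)z\|_6^6$. The
second is bounded by
\[
N^{-1}\|\cD_N(z)\|_2\|z\|_6^3\|z\|_\infty
\lesssim\delta\big(N^{-1}\cB(z,z)+\|z\|_6^6\big).
\]
The third, and the part of degree eight, are $O(\delta^2\|z\|_6^6)$. The
quartic part is nonnegative and can be dropped.
\end{proof}

\section{Frequency envelopes and the bootstrap argument}\label{s:boot}

Let $\|\mathfrak u_0\|_{L^2}\le\delta^2$, and choose an admissible $\alpha$
with
\[
\|\alpha\|_{\ell^2}=\delta,\qquad
\|P_k\mathfrak u_0\|_{L^2}\lesssim\delta\alpha_k .
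\]
The powers of $\delta$ below are not optimal. The correct size will be restored
by scaling.

\begin{theorem}\label{t:boot}
Assume (H1) and (D). If $\delta$ is small enough, then $u$ is global, and on
every interval $[0,T]$
\begin{align}
\|u_k\|_{L^\infty L^2}^2&\le\alpha_k^2,\label{B1}\\
\|u_k\|_6^6&\le\delta\alpha_k^2,\label{B2}\\
\cB(u_k,u_l)&\le\delta^{\frac12}\alpha_k^2,&&|k-l|\le100,\label{B3}\\
\cB(u_k,u_l)&\le|k-l|\,\alpha_k^2\alpha_l^2,&&|k-l|>100.\label{B4}
\end{align}
\end{theorem}

We will show that if \eqref{B1}--\eqref{B4} hold for some $T\ge1$, then they
hold with an additional factor $O(\delta^{1/2})$ on the right. This proves the
theorem by induction on $T$. Indeed, we then have
$\|u_k(T)\|_{L^2}\lesssim\delta^{1/4}\alpha_k$, so Proposition~\ref{p:local}
gives the improved bounds on $[T,T+1]$ too, and adding the two intervals gives
\eqref{B1}--\eqref{B4} on $[0,T+1]$. The same proposition covers $T=1$.

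Through Section~\ref{s:L6} we therefore assume \eqref{B1}--\eqref{B4} on
$[0,T]$. Then
\begin{equation}\label{trans}
\|u_ku_l^h\|_2\lesssim
\begin{cases}
\delta^{\frac14}\alpha_k,&3\le|k-l|\le100,\\
|k-l|^{-\frac12}\alpha_k\alpha_l,&|k-l|>100.
\end{cases}
\end{equation}

\subsection{The energy estimate}
Fix an integer $L\ge2$, a unit bump $\phi$ supported in $[k-L,k+L]$, and $l$
with $|l-k|\le L$. We claim that
\begin{equation}\label{unbal}
\big\|u_l^h\,\phi(D)\big(C(u)-C(u_{[k-10L,k+10L]})\big)\big\|_1
\lesssim\delta^{\frac12}\alpha_k^2 .
\end{equation}
In the lattice expansion, the indices $(k_1,k_2,k_3,l)$ have diameter $d>9L$
and alternating sum at most $2L+3$ in modulus. Lemma~\ref{l:pairs} splits them
into two pairs with separation at least $d/4$, and we use \eqref{trans} twice.
The terms with $d\le400$ are boundedly many, each
$O(\delta^{1/2}\alpha_k^2)$. The others add up to $O(\delta^2\alpha_k^2)$ by
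\eqref{sums}.

Let $v=u_k$ or $v=u_{[k-2,k+2]}$, and $z=u_{[k-30,k+30]}$. They satisfy a
localized equation with $N=\lambda=1$, center $k$, $\sn=\phi(\xi_4)c$ and
$\tau_0=\tau_1=0$. For $f$ we use \eqref{unbal} with $L=3$. For $\cL z$ we use
it with $L=31$, together with \eqref{B2}. For $\cD_1(z)$ we use \eqref{B3}. The
result is
\begin{equation}\label{Ek}
\int_0^T\cE_k\,dt\lesssim\delta^{\frac12}\alpha_k^2 .
\end{equation}
Integrating the mass identity gives
$\sup_t\sM_k\lesssim\delta^{1/2}\alpha_k^2$, which improves \eqref{B1}.

\subsection{The bilinear estimates}
Apply Proposition~\ref{p:mor}(a) to $u_k$ and $u_l$. The first two terms on its
right side are $O(\delta\alpha_k^2\alpha_l^2)$. If $|k-l|\le100$, the last one
is $O(\delta\alpha_k^2)$ by \eqref{B2}, which improves \eqref{B3}. Otherwise it
is bounded by
\[
|k-l|(\alpha_k^2+\alpha_l^2)\sup_h\|zz'^h\|_2^2
\lesssim\delta^{\frac12}\alpha_k^2\alpha_l^2 .
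\]
Here we used \eqref{trans}; its first case occurs only for $|k-l|\le160$, when
$\alpha_k\approx\alpha_l$. This improves \eqref{B4}. It remains to improve
\eqref{B2}.

\section{The normal form and the gauge transformation}\label{s:gauge}

Quadratic expressions will be dominated by $\cU=\sum_k[u_k]_1^2$, which
satisfies
\begin{equation}\label{U}
\|\cU\|_{L^\infty_t(L^1_x\cap L^\infty_x)}\lesssim\delta^2,\qquad
\|\cU\|_3\lesssim\delta .
\end{equation}
For the second bound, expand $\cU^3$. Use \eqref{B2} if the three indices have
diameter at most $100$. Otherwise use \eqref{trans} for two of them and
Bernstein's inequality for the third.

\subsection{The normal form}
Let $\sigma_1=\xi_1-\xi_2=\xi_4-\xi_3$ and
$\sigma_3=\xi_3-\xi_2=\xi_4-\xi_1$, so that $\Delta\xi^2=-2\sigma_1\sigma_3$.
The function
\[
\beta(\eta,\xi)=\frac{c(\eta,\eta,\xi)-\gamma(\xi)\chi(\xi-\eta)}{\xi-\eta}
\]
is smooth, and is $O(\la\xi-\eta\ra^{-1})$ with all derivatives. Set
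\[
c_0=\gamma(\xi_4)\chi(\sigma_1)\chi(\sigma_3),\qquad
c_1=\sigma_3\beta(\xi_1,\xi_4)\chi(\sigma_1)
+\sigma_1\beta(\xi_3,\xi_4)\chi(\sigma_3).
\]
Then $c-c_0-c_1$ satisfies (H1) and vanishes where $\sigma_1\sigma_3=0$. So it
equals $2\sigma_1\sigma_3s$, where $s$ and its derivatives are
$O(\la\sigma_1\ra^{-1}\la\sigma_3\ra^{-1})$. Let $S$ be the form with symbol
$s$, and let $\tu=u+S(u)$. Writing $C=C(u)$, we get
\begin{equation}\label{nf}
\cL\tu=C_0(u)+C_1(u)+Q,\qquad
Q=S(C,\bar u,u)-S(u,\bar C,u)+S(u,\bar u,C).
\end{equation}

\begin{lemma}\label{l:nf}
(a) We have $\|P_kS(u)\|_2\lesssim\delta^{3/2}$,
$\|P_kQ\|_{6/5}\lesssim\delta^{5/2}$ and $\sum_k\|\cL\tu_k\|_2^2\lesssim1$.

(b) There is a sequence $\theta_k\lesssim\delta^2\alpha_k$ with
$\|\theta\|_{\ell^1}\lesssim\delta^3$ and
$\|P_kS(u)\|_{L^\infty L^2}\lesssim\theta_k$. For $|k-l|\ge400$, the bound
\eqref{trans} remains true if one or both factors are replaced by the
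corresponding pieces of $S(u)$, and their $\alpha$ by $\theta$.
\end{lemma}
\begin{proof}
Let $\cH$ be convolution with $\la k\ra^{-1}$. It maps $\ell^p$ to $\ell^q$
whenever $1\le p<q\le\infty$.

(a) In the notation of \eqref{sums}, a term of $P_kC$ or $P_kS(u)$ with bounded
$d$ is $O(\delta^{3/2})$ in $L^2$ by \eqref{B2}. For large $d$, two inputs are
$\gtrsim d$ apart, and the term is
$O(d^{-1/2}\alpha_{k_1}\alpha_{k_2}\alpha_{k_3})$. Hence
$\|P_kC\|_2+\|P_kS(u)\|_2\lesssim\delta^{3/2}$.

H\"older's inequality now gives
\[
\|P_kQ\|_{6/5}\lesssim\delta^{\frac32}\big((\cH a)^2+\cH(a\,\cH a)\big)_k,
\qquad a_j=\|u_j\|_6 .
\]
This is $O(\delta^{5/2})$, since $\|a\|_{\ell^6}\le\delta^{1/2}$. With
$a=\alpha$ the same expression bounds $\|P_kQ\|_2$, and it lies in $\ell^2$
because $\cH\alpha\in\ell^4$. Finally, each term of $P_k(C_0+C_1)$ has one
input at $k+O(1)$ and two at $l+O(1)$ for some $l$. Summing in $l$ with
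\eqref{B2} and \eqref{trans} gives $\|P_k(C_0+C_1)\|_2\lesssim\alpha_k$.

(b) Take
\[
\theta_k=\sum_{|k_1-k_2+k_3-k|\le4}
\frac{\alpha_{k_1}\alpha_{k_2}\alpha_{k_3}}{\la k_1-k_2\ra\la k_3-k_2\ra}.
\]
Then $\theta_k\lesssim\delta^2\alpha_k$ by \eqref{sums}, and
$\|\theta\|_{\ell^1}\lesssim\|\alpha(\cH\alpha)^2\|_{\ell^1}\lesssim\delta^3$.
In each term of a product, some input of the first factor is at least
$(|k-l|-8)/3>100$ away from some input of the second. Apply \eqref{trans} to
this pair and estimate the other inputs in $L^\infty$.
\end{proof}

\subsection{The gauge}
We now remove $C_1$. For a parameter $\xi$, let $\rho(t,x,\xi)$ and
$\rho_1(t,x,\xi)$ be the quadratic forms in $u$ with symbols
\[
\beta(\xi_1,\xi)\chi(\xi_1-\xi_2),\qquad
(\xi_1+\xi_2)\beta(\xi_1,\xi)\chi(\xi_1-\xi_2).
\]
Insert $1=\sum p_l(\xi_1)$. The $l$-th piece of $\rho$ is a form in
$u_{[l-2,l+2]}$ whose symbol is $\la l-\xi\ra^{-1}$ times a unit bump.
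Proposition~\ref{p:df} provides $B_l,R_l,F_l$ for it. With $B=\sum B_l$,
$R=\sum(R_l+2lB_l)$ and $F=\sum F_l$, we obtain
\begin{gather*}
\partial_t(\rho+B)+\partial_x(\rho_1+R)=F,\\
|B|+|B_x|+|R-2\xi B|\lesssim\cU^2,\qquad
\|F\|_{L^1_x}\lesssim\kappa(t):=\sum_l\cE_l(t).
\end{gather*}
By \eqref{Ek}, $\|\kappa\|_{L^1_t}\lesssim\delta^{5/2}$. Define the complex
phase
\[
\Theta(t,x,\xi)=i\int_{-\infty}^x(\rho+B)(t,y,\xi)\,dy .
\]
It satisfies
\begin{equation}\label{Theta}
|\Theta|\lesssim\delta^2,\qquad|\Theta_x|\lesssim\cU,\qquad
i(\partial_t+2\xi\partial_x)\Theta=\rho_1-2\xi\rho+O(\cU^2+\kappa).
\end{equation}
By the linearity in Proposition~\ref{p:df}, these bounds persist under
differentiation in $\xi$.

We write $e(x,D)$ for the left quantization of a symbol $e$, and $e(D,x)$ for
the right one, defined by
$\widehat{e(D,x)v}(\xi)=\widehat{e(\cdot,\xi)v}(\xi)$. Our new unknown is
\[
w=\sum_kP_k\cG\,\tu_{[k-2,k+2]},\qquad \cG=e^\Theta(D,x).
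\]
Since $e^\Theta=1+O(\delta^2)$, we have
$|w_k-\tu_k|\lesssim\delta^2\sum_{|l-k|\le3}[\tu_l]_1$. Interpolating the $L^2$
and $L^\infty$ bounds for $P_kS(u)$, and using Lemma~\ref{l:nf}(b), we find
\begin{equation}\label{w}
\begin{gathered}
\|w_k\|_{L^\infty L^2}\lesssim\alpha_k,\qquad
\|w_k-u_k\|_6^6\lesssim\delta^2\alpha_k^2,\\
\|u_lw_k^h\|_2\lesssim\alpha_k\alpha_l\quad\text{for }|k-l|\ge500 .
\end{gathered}
\end{equation}

We state the equation for $w$ near frequency $0$. A Galilean transformation
gives it near any other integer. Let $R_0=2^{100}$ and $W=\chi(D/4R_0)w$, so
that $\|W\|_6\lesssim\delta^{1/2}$.

\begin{proposition}\label{p:gauge}
We have
\begin{equation}\label{inverse}
\|\chi(D/4R_0)u-e^{-\Theta}(x,D)W\|_2\lesssim\delta^{\frac32}.
\end{equation}
At frequencies $|\xi|\le R_0$,
\begin{equation}\label{reduced}
\cL W=\gamma(D)\cN(W)+g,\qquad g=g^1+g^2,\qquad
\|g^1\|_{6/5}+\|g^2\|_{L^1L^2}\lesssim\delta^{\frac52},
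\end{equation}
where the trilinear form $\cN$ has the $(t,x)$ dependent symbol
\[
n=\chi(\sigma_1)\chi(\sigma_3)
\exp\big(\Theta(\xi_4)-\Theta(\xi_1)-\overline{\Theta(\xi_2)}
-\Theta(\xi_3)\big).
\]
\end{proposition}
\begin{proof}
On a bounded range of $\xi$, Fourier series write $e^{\pm\Theta}$ as a rapidly
convergent sum of products $a(t,x)q(\xi)$, with $q$ a unit bump and
\begin{equation}\label{coef}
|a|\lesssim1,\qquad|a_x|\lesssim\cU .
\end{equation}
As $\|a^h-a\|_3\lesssim\delta|h|$, moving $a$ across a unit bump form creates
an error in which $a$ is replaced by a function of size $\delta$ in $L^3$. The
unit pieces of $u,\tu,w$ have size $\delta^{1/2}$ in $L^6$. So the error is
\begin{equation}\label{move}
O_{L^2}(\delta^{\frac32}),\qquad O_{L^{3/2}}(\delta^2),\qquad
O_{L^{6/5}}(\delta^{\frac52})
\end{equation}
in a linear, quadratic or cubic expression respectively. Moving all
coefficients to the left turns $e^{-\Theta}(x,D)W$ into $\chi(D/4R_0)\tu$.
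Lemma~\ref{l:nf}(a) then gives \eqref{inverse}.

The identity $\partial_x^2(ev)=ev_{xx}+2\partial_x(e_xv)-e_{xx}v$ implies
\[
\cL\cG v=\cG\cL v+(e^\Theta Z)(D,x)v,\qquad
Z=i(\partial_t+2\xi\partial_x)\Theta-\Theta_{xx}-\Theta_x^2 .
\]
By \eqref{Theta}, $Z=-V+O(\cU^2+\kappa)$, where $V=2\xi\rho-\rho_1+i\rho_x$ has
symbol
\[
2(\xi-\xi_1)\beta(\xi_1,\xi)\chi(\xi_1-\xi_2).
\]
Thus $V=O(\cU)$, and
$P_kV(D,x)u_{[k-2,k+2]}=P_kV(D,x)u=P_kC_1(u)$.

Let $\equiv$ denote equality up to a term with the bounds required of $g$. For
$|k|\le R_0+1$, we get from \eqref{nf}, Lemma~\ref{l:nf}(a) and \eqref{move}
\[
\begin{aligned}
\cL P_k\cG\tu_{[k-2,k+2]}
&\equiv P_k\cG\,(C_0(u)+C_1(u))_{[k-2,k+2]}
-P_k(e^\Theta V)(D,x)u_{[k-2,k+2]}\\
&\equiv(p_ke^\Theta)(x,D)\,C_0(u).
\end{aligned}
\]
Substitute \eqref{inverse} in each entry of $C_0$. Move the coefficients to the
output, and then move $p_k(D)\gamma(D)$ to their left. This gives
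$P_k\gamma(D)\cN(W)$, again up to $\equiv$. Summing in $k$ proves
\eqref{reduced}.
\end{proof}

\section{The localized Strichartz bound}\label{s:L6}

In this section we prove that
\begin{equation}\label{goal}
\|w_k\|_6^6\lesssim\delta^2\alpha_k^2 .
\end{equation}
By \eqref{w}, this improves \eqref{B2} and completes the proof of
Theorem~\ref{t:boot}.

\subsection{Tiles and cells}
Let $\Lambda=R_0^2$, $\nu=T^{-1/2}$ and $\ell=c_*(\gamma+\nu)$. The constant
$c_*>0$ depends only on (H1), and is chosen so that
$\ell,|\ell'|\le\Lambda^{-2}$.

A \emph{tile} $I$ consists of a dyadic scale $N=N_I\le1$ and a center
$\xi_I\in N\Z$ with $\ell(\xi_I)\le N$. It is a \emph{cell} if also
$N\le\Lambda\ell(\xi_I)$. For tiles of the same scale we write $I\sim J$ if
$|\xi_I-\xi_J|\le\Lambda N$, and either $|\xi_I-\xi_J|\ge3N$ or both are cells.
Let $\cT_k$ be the finite set of tiles centered in $[k,k+1)$. Define
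\begin{align*}
w_I&=p_0((D-\xi_I)/N)w,&
z_I&=\chi((D-\xi_I)/2^{20}N)w,\\
\cB_I&=N^{-1}\sum_{J\sim I}\cB(w_I,w_J),&
\lambda_I&=N+\ell(\xi_I)/N .
\end{align*}
Note that $\lambda_I\le2$, and $\lambda_I\approx1$ for cells.

Since $\ell\ge0$ and $\ell''$ is bounded, Taylor's formula gives
$|\ell'|\lesssim\sqrt\ell$. For $|\xi-\xi_I|\lesssim N$ it follows that
\begin{equation}\label{gamma}
N+\ell(\xi)/N\approx\lambda_I,\qquad
|\gamma^{(j)}(\xi)|\lesssim\lambda_IN^{1-j},\quad j\ge0 .
\end{equation}
Let $I^*=\{|\xi-\xi_I|\le2\Lambda N\}$. A given $\xi$ lies in $O(1)$ of these
intervals at each scale, and only if $N\ge\ell(\xi)/2$. Summing a geometric
series gives the packing bound
\begin{equation}\label{pack}
\sum_I\lambda_I1_{I^*}\lesssim1 .
\end{equation}

We use a second continuity argument. On $[0,T']\subset[0,T]$ let
\[
X_k=\sum_{I\in\cT_k}\big(\cB_I+\lambda_I\|w_I\|_{L^\infty L^2}^4\big)
+\sum_{\text{cells }I\in\cT_k}\|w_I\|_6^6 .
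\]
We will prove the implication
\begin{equation}\label{inner}
X_k\le\delta\alpha_k^2\ \text{ for all }k\qquad\Longrightarrow\qquad
X_k+\|w_k\|_6^6\lesssim\delta^2\alpha_k^2\ \text{ for all }k .
\end{equation}
Each $X_k$ is continuous in $T'$. By Bernstein's inequality
$X_k\le C(T)\alpha_k^4$, and $\alpha_k\to0$, so $\sup_k\alpha_k^{-2}X_k$ is
continuous too. At $T'=0$ it is $O(\delta^2)$ by \eqref{pack}. Hence
\eqref{inner} implies \eqref{goal}.

From now on we assume the left side of \eqref{inner} and take all norms on
$[0,T']$. We write the estimates for $k=0$; each holds for every $k$ by
Galilean symmetry. Set
\[
\bb_N=\sum_{N_J=N,\ |\xi_J|\le\Lambda}\cB_J,\qquad
\mu_I=\|1_{I^*}(D)w\|_{L^\infty L^2}^2 .
\]
Then
\begin{equation}\label{hyp}
\sum_N\bb_N+\sum_{I\in\cT_0}\lambda_I\mu_I^2
+\sum_{\text{cells }I\in\cT_0}\|z_I\|_6^6\lesssim\delta\alpha_0^2\le\delta^3 .
\end{equation}
Indeed, $I^*$ is covered by $O(1)$ tiles of scale $\min(1,2N)$ and comparable
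$\lambda$. If $I$ is a cell, the frequencies of $z_I$ are covered by $O(1)$
cells of a common scale between $2\ell(\xi_I)$ and $4\ell(\xi_I)$.

For dyadic $K\lesssim R_0$ we write $K'=\min(1,2^{-10}K)$, so that
$K'\approx K$.

\subsection{The Whitney decomposition}

\begin{lemma}\label{l:whitney}
We have
\begin{align}
\|W\|_6^6&\lesssim\sum_{\text{cells }J,\ |\xi_J|\le\Lambda}\|w_J\|_6^6
+\delta^2\sum_N\bb_N,\label{W1}\\
\sum_{I\in\cT_0}N_I^{-1}\cB(z_I,z_I)&\lesssim\sum_N\bb_N .\label{W2}
\end{align}
\end{lemma}
\begin{proof}
Write $\|W\|_6^6$, respectively $\|\partial_x(z_I\bar z_I^h)\|_2^2$, as an
integral over six, respectively four, frequencies with $\Delta\xi=0$. Insert a
smooth dyadic partition of unity into the regions
\[
K/2\le\Big(\sum_{i<j}|\xi_i-\xi_j|^2+2^{40}\ell(\xi_1)^2\Big)^{\frac12}\le2K,
\]
and split each entry at scale $K'$. The resulting cutoffs are bumps at scale
$K'$. All intervals which occur are tiles, since $\ell\le\min(1,2^{-18}K)$ on
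them. In each term the centers are within $3K\le\Lambda K'$ of each other, and
each tile occurs in $O(1)$ terms. There are two cases.

If $2^{20}\ell(\xi_1)\ge K/4$ somewhere in the support of a term, then all its
tiles are cells. A six-linear term is then bounded by $\sum\|w_J\|_6^6$, summed
over its tiles. A four-linear term still has its two derivatives, and is
bounded by $K'\sum\cB_J$.

Otherwise the centers have diameter at least $K/10$ and alternating sum at most
$6K'$ in modulus. Lemma~\ref{l:pairs} provides two disjoint separated pairs
$J\sim\tilde J$, and $\|w_Jw_{\tilde J}^h\|_2^2\lesssim\cB_J/K'$. In a
six-linear term the other two factors are $O(K'^{1/2}\delta)$ in $L^\infty$,
which gives $\delta^2\sum\cB_J$. In a four-linear term the symbol has size
$K^2$, which gives $K'\sum\cB_J$.

This proves \eqref{W1}. It also shows that
$\cB(z_I,z_I)\lesssim\sum N_J\cB_J$, summed over tiles with
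$N_J+|\xi_J-\xi_I|\lesssim N_I$. For fixed $J$ the sum of $N_J/N_I$ over such
$I$ is bounded, and \eqref{W2} follows.
\end{proof}

\subsection{The error bounds}
Let $\psi_I=\chi((\xi-\xi_I)/2N)$. For $I\in\cT_0$ we consider $v_I=\phi(D)w$
with $\phi=p_0((\xi-\xi_I)/N)$. If $I$ is a cell we also allow $\phi=\psi_I^3$.

\begin{lemma}\label{l:err}
The functions $v_I,z_I$ satisfy a localized equation with scale $N$, center
$\xi_I$, strength $\lambda_I$ and symbol
$\sn=(\phi\gamma)(\xi_4)\,\chi(D_x/N)n$. Moreover,
\begin{equation}\label{EI}
\cE_I\lesssim\int[\phi(D)g]_N[v_I]_N\,dx+\lambda_IH+G_N+\lambda_I\mu_IY_I .
\end{equation}
Here $H,G_N,Y_I$ are nonnegative functions of time, $H$ does not depend on $I$,
$G_N$ depends only on its scale, and
\[
\|H\|_{L^1_t}+\sum_N\|G_N\|_{L^1_t}+\sup_I\|Y_I\|_{L^1_t}\lesssim\delta^3 .
\]
\end{lemma}
\begin{proof}
On the diagonal $n=e^{-2\Re\Theta}$, so $\sn$ is real there. Its size is given
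by \eqref{gamma}. We take
\[
H=\|g^1\|_{L^{6/5}_x}\|W\|_{L^6_x}+\|g^2\|_{L^2_x}\|W\|_{L^2_x}
+\|W\|_{L^6_x}^6+\|\cU\|_{L^3_x}^3 .
\]
We can choose $\tau_1=\omega_N*\cU$, so the last term in \eqref{E} is
$O(\lambda_IH)$. The sum of $N^{-1}\int\cD_N(z_I)^2dx$ over all $I\in\cT_0$ of
scale $N$ is included in $G_N$, as \eqref{W2} and \eqref{hyp} permit. Three
terms remain.

\medskip
\emph{A. The source $f$.}
Put $W_{\le K}=\chi((D-\xi_I)/K)W$ and $K_0=2^{20}N$, so that
$z_I=W_{\le K_0}$. Let $\cN^K$ have symbol $\chi(2^{10}D_x/K)n$. Telescoping in
\eqref{reduced} gives
\begin{equation}\label{split}
\begin{gathered}
\cL\phi(D)W=\cN_\phi(W_{\le K_0})+\phi(D)g+f^{com}
+\sum_{K_0\le K\le16R_0}f_K,\\
f_K=(\phi\gamma)(D)\big(\cN^K(W_{\le2K})-\cN^K(W_{\le K})\big).
\end{gathered}
\end{equation}
The term $f^{com}$ collects the discarded high frequencies of the coefficients,
and the commutator of $(\phi\gamma)(D)$ with the coefficient in the first term.
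As before, $n$ is a rapidly convergent sum of unit bumps with coefficients
satisfying \eqref{coef}. We have
$\|(1-\chi(D/K))a\|_{L^3_x}\lesssim K^{-1}\|\cU\|_{L^3_x}$, and $\phi\gamma$ is
$\lambda_IN$ times a bump. Therefore
\[
\|f^{com}\|_{L^{6/5}_x}\lesssim\lambda_I\|\cU\|_{L^3_x}\|W\|_{L^6_x}^3,
\]
which contributes $O(\lambda_IH)$.

In $\int[f_K]_N[\phi(D)W]_N\,dx$, split all four entries at scale $K'$. The
intervals are tiles, because $\ell\le\min(1,N+3K\Lambda^{-2})\le K'$ on them.
In each term one input is at distance at least $K/2$ from $\xi_I$. So the four
centers have diameter between $K/3$ and $5K$, while their alternating sum is at
most $K/100$ in modulus. By Lemma~\ref{l:pairs} the integral is bounded by
\begin{equation}\label{GNK}
\frac N{K^2}\sum_{J\sim\tilde J,\ N_J=K',\ |\xi_J|\le\Lambda}\
\int\|\partial_x(w_J\bar w_{\tilde J}^h)\|_{L^2_x}^2\,d\pi_{N,K}(h).
\end{equation}
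The measure $\pi_{N,K}$ has mass $O(1)$. It is built from convolutions of
$\omega_N,\omega_K,\omega_1$, so it does not depend on $\xi_I$. The time
integral of \eqref{GNK} is $O((N/K)\bb_{K'})$, and these bounds have sum
$O(\delta^3)$ over $N\le K$. We include the sum of \eqref{GNK} over $K$ in
$G_N$.

\medskip
\emph{B. The term containing $\cL z_I$.}
Use \eqref{split} again, with $\phi=\chi((\xi-\xi_I)/2^{20}N)$ and
$K_0=2^{40}N$. Its first term contributes $O(\lambda_I^2\|W\|_{L^6_x}^6)$. For
the others use $N^{-1}[z_I]_N^2\lesssim1$. Then $g$ contributes
$O(\lambda_IH)$, while $f^{com}$ and $f_K$ are treated exactly as in A.

\medskip
\emph{C. The term containing $\tau_0$.}
Here $D_t=\partial_t+2\xi_I\partial_x$. For bounded $\xi$, \eqref{Theta} and
$\Theta_x=i(\rho+B)$ give
\[
iD_t\Theta=\rho_1-2\xi_I\rho+O(\cU^2+\kappa).
\]
The quadratic part has symbol
$(\xi_1+\xi_2-2\xi_I)\beta(\xi_1,\xi)\chi(\xi_1-\xi_2)$. Split it using
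$\chi(\xi_1/R_0)$. In the low frequency portion, replace $u$ by $W$ using
\eqref{inverse} and \eqref{move}. It follows that $D_tn$ is a rapidly
convergent sum of unit bumps multiplied by functions $y$ of four types:
\begin{enumerate}[label=(\arabic*)]
\item $\|y\|_{3/2}\lesssim\delta^2$;
\item $|y|\lesssim\kappa(t)$;
\item $|y|\lesssim\sum_{|l|\ge R_0/4}[u_l]_1^2$;
\item $y$ or $\bar y$ equals $a\cdot(D-\xi_I)W^h\cdot\overline{W^{h'}}$, with
$a$ as in \eqref{coef}.
\end{enumerate}
For each type we must bound $\lambda_IN^{-1}\int|\chi(D/N)y|\,[z_I]_N^4\,dx$.
Since $[z_I]_N^2\lesssim N\mu_I$, this can be put in the last term of
\eqref{EI} whenever
\begin{equation}\label{Y}
\iint|\chi(D/N)y|\,[z_I]_N^2\,dx\,dt\lesssim\delta^3 .
\end{equation}
For types (1) and (2), \eqref{Y} follows from H\"older's inequality. For type
(3) it follows from the last bound in \eqref{w}.

For type (4), decompose both copies of $W$ as $\sum_{K\ge K_1}W_K$. Here
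$K_1=2^{40}N$, $W_{K_1}=W_{\le K_1}$, and $W_K=W_{\le K}-W_{\le K/2}$ for
$K>K_1$. Let $K\ge\tilde K$ be the two indices.

The part with $K\le2^{10}K_1$ is $O(N\|W\|_{L^6_x}^2)$ in $L^3_x$. We estimate
it directly, without \eqref{Y}, and it contributes $O(\lambda_IH)$.

If $K>2^{10}K_1$ and $\tilde K\ge2^{-10}K$, then both factors are separated
from $z_I$. Splitting into tiles gives
$K\|W_Kz_I^h\|_2^2\lesssim\bb_{K'}$, and likewise for $\tilde K$. So \eqref{Y}
follows from \eqref{hyp}.

If $\tilde K<2^{-10}K$, then only the portion $a_K$ of $a$ at frequencies
comparable to $K$ survives $\chi(D/N)$. The sum of these terms may thus be
replaced by a function bounded by
\[
\sum_KK|a_K|\big(\cM W_K^h\,\cM W^{h'}+\cM W^h\,\cM W_K^{h'}\big).
\]
By Cauchy--Schwarz in $K$ and the Littlewood--Paley and Fefferman--Stein
inequalities, its $L^{3/2}$ norm is $O(\|a_x\|_3\|W\|_6^2)=O(\delta^2)$. This
is type (1).
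\end{proof}

\subsection{Summation over scales}
Introduce the weights
\[
\sW_I(t)=\int m_I(\eta)|\hat w(t,\eta)|^2\,d\eta,\qquad
m_I(\eta)=1_{I^*}(\eta)\big(1_{|\eta-\xi_I|\ge2N}+\lambda_I\big).
\]
They dominate $\lambda_I\sM_I$, and also $\sM_J$ for all $J\sim I$. For cells
they dominate $\sM_I$. We claim that
\begin{equation}\label{total}
\sup_t\sum_{I\in\cT_0}\sM_I\sW_I+\sum_{I\in\cT_0}\int\sW_I\cE_I\,dt
\lesssim\delta^2\alpha_0^2 .
\end{equation}

The sets $\{(\xi,\eta):|\xi-\xi_I|\le N,\ 2N\le|\eta-\xi_I|\le2\Lambda N\}$
have bounded overlap. Together with \eqref{pack}, which handles the cells and
all terms containing $\lambda_I$, this bounds the first sum by $O(\alpha_0^4)$.

For the second sum we use \eqref{EI}. At each time,
\[
\sum_{I\in\cT_0}\lambda_I\sW_I\lesssim\alpha_0^2,\qquad
\sum_{I\in\cT_0,\ N_I=N}\sW_I\lesssim\alpha_0^2,\qquad\sW_I\lesssim\mu_I .
\]
With \eqref{hyp}, these show that the terms $H$, $G_N$ and $Y_I$ contribute
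$O(\delta^3\alpha_0^2)$. The same holds for the term containing $g$, once we
know that for each $t$ and $\eta$
\[
\sum_{I\in\cT_0}m_I(\eta)\int[\phi(D)g]_N[v_I]_N\,dx\lesssim H(t).
\]
For cells, and for the part $\lambda_I1_{I^*}$ of $m_I$, this follows from
\eqref{pack}. Among the remaining tiles there are $O(1)$ of each scale $N$, and
their multipliers $\phi$ are supported where $|\xi-\eta|\approx N$. They form
$O(1)$ Littlewood--Paley families centered at $\eta$. So we can use
Cauchy--Schwarz in $I$, and then the square function and Fefferman--Stein
bounds in $L^{6/5}_x\times L^6_x$ and in $L^2_x\times L^2_x$. This proves
\eqref{total}.

\subsection{Closing the argument}
We now establish \eqref{inner}.

\medskip
\emph{The masses.}
Differentiating $|\int M^\sharp dx|^2$ for $v=w_I$, and using
$\|B_m\|_{L^1_x}\lesssim\mu_I^2$, gives
\[
\lambda_I\|w_I\|_{L^\infty L^2}^4\lesssim\sM_I\sW_I\big|_{t=0}
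+\int\sW_I\cE_I\,dt+\delta^4\lambda_I\mu_I^2 .
\]
By \eqref{total} and \eqref{hyp}, the sum over $\cT_0$ is
$O(\delta^2\alpha_0^2)$.

\medskip
\emph{The cells.}
Suppose that $\gamma(\xi_I)\ge\nu$. Then $\gamma\approx N$ near the support of
$\psi_I$. Since $n=\chi(\sigma_1)\chi(\sigma_3)(1+O(\delta^2))$,
Proposition~\ref{p:mor}(b) applies with $\phi=\psi_I^3$. As $\psi_I=1$ on the
frequencies of $w_I$, it bounds $\|w_I\|_6^6$. By \eqref{total}, \eqref{hyp}
and \eqref{W2}, the sum over these cells is $O(\delta^2\alpha_0^2)$.

The other cells have $N\lesssim\nu$. By Bernstein's inequality and
\eqref{pack}, they contribute $O(T\nu^2\alpha_0^6)=O(\alpha_0^6)$.

The resulting bound for cells holds for every $k$, so \eqref{W1} yields
\begin{equation}\label{W6}
\|W\|_6^6\lesssim\delta^2\alpha_0^2 .
\end{equation}

\medskip
\emph{The bilinear norms.}
The map $W\mapsto(z_I)_{I\in\cT_0}$ is bounded from $L^p_x$ to
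$\ell^p(\lambda_I;L^p_x)$ for $p=2$, by \eqref{pack}, and also for $p=\infty$.
By interpolation and \eqref{W6},
\[
\sum_{I\in\cT_0}\lambda_I\|z_I\|_6^6\lesssim\delta^2\alpha_0^2 .
\]
Apply Proposition~\ref{p:mor}(a) to each pair $I\sim J$. Here $d\lesssim1$ and
$\lambda_I\approx\lambda_J$, so its last term is
$O(\lambda_I\|z_I\|_6^6+\lambda_J\|z_J\|_6^6)$. Its other terms are summed by
\eqref{total}, used for all $|k|\le\Lambda+1$. Hence
$\sum_{I\in\cT_0}\cB_I\lesssim\delta^2\alpha_0^2$.

\medskip
This proves \eqref{inner}, and with it \eqref{goal} and Theorem~\ref{t:boot}.

\section{Global bilinear and Strichartz estimates}\label{s:global}

Now $\delta$ is fixed. By time reversal, the bounds of Theorem~\ref{t:boot},
\eqref{U} and Lemma~\ref{l:nf} hold on the whole time line, up to constants.

\begin{proposition}\label{p:global}
If $\|\mathfrak u_0\|_{L^2}\le\delta^2$, then
\[
\|u\|_{L^\infty L^2}+\|u\|_6
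+\sup_h\|(1+|D|)^{-\frac12}\partial_x(u\bar u^h)\|_2\lesssim1 .
\]
\end{proposition}
\begin{proof}
The first bound follows from \eqref{B1}. Let $\Pi=\chi(2^{-12}D)$.

\medskip
\emph{A. The bilinear bound at low frequency.}
Write $\Pi\partial_x(u\bar u^h)=\Pi\sum_ky_k$, with
$y_k=\sum_{|l-k|\le2^{13}}\partial_x(u_k\bar u_l^h)$. By \eqref{B3} and
\eqref{B4}, $\|y_k\|_2\lesssim\alpha_k$. For $|k-k'|\ge2^{15}$, two uses of
\eqref{trans} give $\|y_ky_{k'}\|_1\lesssim\alpha_k^2\alpha_{k'}^2$. Hence
$\|\sum y_k\|_2\lesssim1$.

\medskip
\emph{B. The bilinear bound at high frequency.}
We show that
\begin{equation}\label{high}
\||D|^{\frac12}(1-\Pi)(u\bar u^h)\|_2\lesssim1 .
\end{equation}
Substitute $u=\tu-S(u)$. By orthogonality in the output frequency and
Lemma~\ref{l:nf}(b), the terms containing $S(u)$ have squared norm bounded by
\[
\sum_j\Big(\sum_{k-l=j}\theta_k\alpha_l\Big)^2
\le\|\theta\|_{\ell^1}^2\|\alpha\|_{\ell^2}^2 .
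\]

In the squared norm of the remaining term, insert the weight $\chi(t/T)$ with
$T\ge1$, and expand on the lattice. We obtain quartic integrals with
$|\Delta k|\le4$ and $d=|k_1-k_2|\ge2000$, whose symbols are $d$ times unit
bumps. Put $j=k_3-k_2=k_4-k_1+O(1)$ and $a_k=\alpha_k+\|\cL\tu_k\|_2$. We claim
that each integral is
\begin{equation}\label{quad}
O\big(\la j\ra^{-\frac32}a_{k_1}a_{k_2}a_{k_3}a_{k_4}\big).
\end{equation}
If $|j|\le10$, use the bilinear bound for the pairs $(k_1,k_2)$ and
$(k_3,k_4)$. If $|j|>10$, divide the symbol by
$\Delta\xi^2=-2\sigma_1\sigma_3$ and integrate by parts in time. The new symbol
is $|j|^{-1}$ times a unit bump. One entry becomes $\cL\tu_{k_i}$ or
$T^{-1}\chi'(t/T)\tu_{k_i}$, and is $O(a_{k_i})$ in $L^2$. The other three
contain a pair with separation $\max(d,|j|)+O(1)$. We estimate this pair in
$L^2$ and the last entry in $L^\infty$, which gives \eqref{quad}.

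For fixed $j$ the products in \eqref{quad} add up to $O(\|a\|_{\ell^2}^4)$ by
Cauchy--Schwarz, and $\|a\|_{\ell^2}\lesssim1$ by Lemma~\ref{l:nf}(a). Summing
in $j$ and letting $T\to\infty$ proves \eqref{high}.

\medskip
\emph{C. The $L^6$ bound.}
We have $|\Pi(|u|^2)|\lesssim\cU$, which lies in $L^3$. To $f=(1-\Pi)|u|^2$ we
apply the Gagliardo--Nirenberg inequality
$\|f\|_{L^3_x}^3\lesssim\|f\|_{L^1_x}\||D|^{1/2}f\|_{L^2_x}^2$, and then
\eqref{high}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\epsilon_0=\delta^2$ and $\mu=\delta^4\epsilon^{-2}\ge1$. The function
$\mu u(\mu^2t,\mu x)$ has data of norm at most $\delta^2$, and its equation
satisfies (H1) and (D) with the same constants. Applying
Proposition~\ref{p:global} and scaling back, we get
\[
\|u\|_{L^\infty L^2}+\|u\|_6\lesssim\mu^{-\frac12},\qquad
\|(\mu^{-1}+|D|)^{-\frac12}\partial_x(u\bar u^h)\|_2\lesssim\mu^{-1}.
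\]
As $\mu^{-1}\approx\epsilon^2$, these are (i)--(iii). The truncation of $c$ is
removed as in Section~\ref{s:local}, after decreasing $\epsilon_0$ if needed.
\end{proof}

\section{Necessity of the defocusing condition}\label{s:nec}

\begin{proof}[Proof of Theorem~\ref{t:converse}]
By Galilean symmetry it is enough to show that
$\gamma_0=\gamma(0)\in[0,\infty)$. Write $u(t,x)=\mu v(\mu^2t,\eta x)$. Then
\begin{equation}\label{limit}
iv_t+(\eta/\mu)^2v_{xx}=C_\eta(v),\qquad c_\eta(\xi)=c(\eta\xi).
\end{equation}
We fix Schwartz data $v_0$ and let $\eta\to0$, with $\mu=\eta^{3/4}$ or
$\mu=\eta$. In both cases
$\|u(0)\|_{L^2}=\mu\eta^{-1/2}\|v_0\|_{L^2}\to0$, so the assumed bounds apply.

On the space $\{v:\hat v\in L^1\cap L^2\}$ the forms $C_\eta$ are uniformly
bounded. By dominated convergence they tend strongly to $\gamma_0|v|^2v$. The
linear groups in \eqref{limit} are isometric on this space and also converge
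strongly. By Gronwall's inequality, the solutions converge in this space to the
solution of the limiting equation, uniformly on compact subintervals of its
lifespan. In particular they converge in $L^2_x\cap L^6_x$. The same argument
shows that for fixed $\eta$ they are the limits of the truncated solutions of
Section~\ref{s:local}, so they coincide with the $L^2$ solutions.

Suppose that $\Im\gamma_0\ne0$. Take $\mu=\eta^{3/4}$ and $v_0=\chi$. The
limiting equation is $iv_t=\gamma_0|v|^2v$, and
\[
|v(t,x)|^2=(1-2t\,\Im\gamma_0)^{-1}\qquad\text{for }|x|\le\tfrac12 .
\]
So $\|v(t)\|_{L^2}$ is unbounded as $t\to(2\Im\gamma_0)^{-1}$. This contradicts
the assumed bound on $\|u(t)\|_{L^2}/\|u(0)\|_{L^2}$.

Suppose that $\gamma_0<0$. Take $\mu=\eta$, which leaves the ratio
$\|u\|_6/\|u(0)\|_{L^2}$ unchanged. The limiting equation is the focusing cubic
NLS, and we choose $v_0$ so that its solution is
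$(2/|\gamma_0|)^{1/2}e^{it}\operatorname{sech}x$. The $L^6$ norm of this
solution on $[0,T]$ tends to infinity with $T$, which contradicts the assumed
Strichartz bound.
\end{proof}

\end{document}
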